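\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\1}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[A universal stability principle]{Proof of a universal stability principle\\ for rearrangement inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frank and Lieb derived the roundness of large flocks from a rearrangement inequality with a quadratic remainder. Such remainders have been established for one functional at a time. We show that they have a common geometric source. Every set can be transformed, by a limit of polarizations, into a smooth convex body of comparable asymmetry. Up to an arbitrarily small relative error this body always has the same shape, namely a ball deformed by a cubic harmonic. Consequently, a functional that decreases under polarization and is twice differentiable at the ball is quadratically stable among all measurable sets, unless its second variation vanishes in every odd direction. The smoothing is done by the porous medium equation, which we obtain as a limit of Schwarz symmetrizations.
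\end{abstract}

\maketitle

\section{Introduction and main result}

Many quantities are smallest, among sets of given volume, for a ball. Examples are the perimeter, the first Dirichlet eigenvalue, the capacity and the attractive energy $\iint_{E\times E}|x-y|^\alpha\,dx\,dy$ of a flock. To prove that large flocks are spherical, Frank and Lieb \cite{FL} needed to know that the excess over the ball controls the \emph{square} of the distance from balls. They took this from a theorem of Christ \cite{Ch}. They also pointed out that the regularity theory on which related results for the perimeter rest has no counterpart for their energy. In this paper we reduce stability questions to smooth sets by a method that does not depend on the functional.

Let $N\geq2$, let $B\subset\R^N$ be the unit ball and let $\M$ be the space of measurable sets of measure $|B|$, modulo null sets, with the metric $|E\Delta F|$. The asymmetry of $E\in\M$ is
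$$
A[E]:=(2|B|)^{-1}\inf_{z\in\R^N}|E\Delta(B+z)|\,.
$$
If $H$ is a half-space and $\sigma$ is the reflection in its boundary, the \emph{polarization} of $E$ is
$$
E^H:=\big((E\cup\sigma E)\cap H\big)\cup(E\cap\sigma E)\,.
$$
We denote by $\PP(E)$ the closure in $\M$ of the collection of sets obtained from $E$ by finitely many polarizations and isometries.

We call $\F:\M\to(-\infty,\infty]$ a \emph{polarization functional} if it is lower semicontinuous, invariant under isometries and satisfies $\F[E^H]\leq\F[E]$ for all $E$ and $H$. All the examples above are of this kind, as are their fractional versions, provided boundary conditions are imposed almost everywhere. Such a functional satisfies $\F[E]\geq\F[K]$ for every $K\in\PP(E)$. The classical inequalities $\F[E]\geq\F[B]$ thus all follow from the single fact that $B\in\PP(E)$; see \cite{BaTa,BrSo}.

We shall prove a quantitative form of this fact. For a small function $\phi$ on $\Sph^{N-1}$ with integral zero, let
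$$
K_\phi:=\{r\omega:\ \omega\in\Sph^{N-1},\ r\geq0,\ r^N<1+N\phi(\omega)\}\in\M\,.
$$
We say that $\phi$ is \emph{zonal} if it depends only on $\omega_N$. The zonal spherical harmonic of degree three is
$$
Y_3(\omega):=\big((N+2)\,\omega_N^3-3\,\omega_N\big)/(N-1)\,.
$$

\begin{theorem}\label{main}
Let $N\geq2$, let $k\geq0$ be an integer and let $\eta>0$. There is a $c_{N,k,\eta}>0$ such that for every $E\in\M$ and every $0<\epsilon\leq c_{N,k,\eta}\,A[E]$ one can find a smooth zonal function $\psi$ of integral zero with
$$
K_{\epsilon(Y_3+\psi)}\in\PP(E)\qquad\text{and}\qquad\|\psi\|_{C^k}\leq\eta\,.
$$
In particular, $\F[E]\geq\F[K_{\epsilon(Y_3+\psi)}]$ for all polarization functionals simultaneously.
\end{theorem}

\begin{remarks}
(1) For $k\geq2$ and small $\eta$ and $\epsilon$, the set $K_{\epsilon(Y_3+\psi)}$ is a smooth convex body of revolution whose asymmetry is comparable to $\epsilon$; see \eqref{eq:asym}. Hence a stability inequality for a polarization functional, with any exponent, holds for all measurable sets as soon as it holds for these bodies. No differentiability of the functional is required.\\
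(2) The size of $\epsilon$ is optimal up to the constant, because $A$ is itself a polarization functional.\\
(3) One cannot replace $Y_3$ by a function that is not odd. In particular, ellipsoids will not do. Indeed, the essential diameter is a polarization functional. It equals $2+O(\epsilon^2)$ for $K_{\epsilon Y_3}$, while it grows linearly under every deformation that is not odd.\\
(4) Compactness is used to produce certain sets, but not to produce constants. Thus $c_{N,k,\eta}$ could be computed, although we do not try to optimize it.
\end{remarks}

For differentiable functionals one can say exactly when there is a quadratic remainder. We say that $\F$ has \emph{second variation} $Q$ if $\F[B]<\infty$ and, for some $k$, $Q$ is a bounded quadratic form on $\{\phi\in C^k(\Sph^{N-1}):\int\phi=0\}$ with
\begin{equation}\label{eq:taylor}
\F[K_\phi]=\F[B]+Q[\phi]+o(\|\phi\|_{C^k}^2)\,.
\end{equation}

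\begin{theorem}\label{criterion}
Let $\F$ be a polarization functional with second variation $Q$. The following are equivalent.
\begin{enumerate}
\item[(i)] There is a $c>0$ such that $\F[E]\geq\F[B]+c\,A[E]^2$ for all $E\in\M$.
\item[(ii)] $Q[Y_3]\neq0$.
\item[(iii)] $Q[\phi]\neq0$ for at least one $\phi$ with $\phi(-\omega)=-\phi(\omega)$.
\end{enumerate}
\end{theorem}

Arguments based on level sets often yield the exponent three instead of two; see \cite{BD} for a survey. This loss can be repaired afterwards.

\begin{corollary}\label{cubic}
Let $\F$ be as in Theorem \ref{criterion} and let $\epsilon\mapsto\F[K_{\epsilon Y_3}]$ be three times differentiable at zero. If $\F[E]\geq\F[B]+c\,A[E]^3$ on $\M$ for some $c>0$, then $\F[E]\geq\F[B]+c'A[E]^2$ on $\M$ for some $c'>0$.
\end{corollary}

Let us compare these results with earlier ones. Quadratic stability was proved for the perimeter in \cite{FMP}, after work of Fuglede \cite{Fu} on nearly spherical sets and of Hall \cite{Ha}, who used bodies of revolution; other proofs appear in \cite{FiMP,CiLe,HeLa}. It is known for the first eigenvalue \cite{BDV,FuZh}, recently with an effective constant \cite{GMR}, for the capacity \cite{DMM}, for fractional perimeters \cite{FFMMM} and for Riesz's inequality \cite{Ch,FL,FL2}. The fractional eigenvalue and capacity were treated this year \cite{GNR,Cap}.

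The closest precedent for Theorem \ref{main} is the selection principle of Cicalese and Leonardi \cite{CiLe}; see also \cite{BDV,AKN}. It replaces a set by a minimizer of a penalized problem, and so it needs a regularity theory for each new functional. The general results of Dambrine and Lamboley \cite{DaLa} start from the second variation, as Theorem \ref{criterion} does, but their conclusions concern smooth sets near the optimizer.

By Theorem \ref{main}, the Euclidean stability inequalities for a single set in the above list all follow from their restrictions to smooth, nearly spherical sets. Moreover, condition (iii) can be checked without finding the spectrum of $Q$. We illustrate this in Proposition \ref{example}, where unique continuation gives sharp stability for a class of nonlinear energies without any homogeneity. Inequalities that cannot be proved by polarization, such as Christ's theorem for three arbitrary sets, are outside the scope of our method.

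\medskip

The difficulty in proving Theorem \ref{main} is that polarizations which make a set smoother also make it rounder. If $E$ differs from a ball by fine oscillations, then smoothing it erases its asymmetry. We therefore begin by moving the asymmetry to low frequencies. In Step 1 we bring $E\Delta B$, on average, within distance $O(A[E])$ of the sphere. This plays the role of the confinement to a shell in \cite{Ch,FL}. In Step 2 we show that one further polarization makes a moment of bounded degree as large as $A[E]$. Such a moment survives the smoothing in Step 3. In Step 4 we use the nonlinearity of polarization to transfer it to degree three.

Some ingredients are borrowed. Choosing an extremal element among polarizations goes back to \cite{BaTa}. The continuity argument in Step 0 is modeled on Christ's use of a flow \cite{Ch}. That reflection properties imply Lipschitz bounds is familiar from the moving plane method \cite{ChGu,FeKi}. Steiner symmetrizations in slowly turning directions were studied in \cite{BBGV}, but we know of no reference for their relation to the porous medium equation.

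Section \ref{sec:tools} collects facts about polarization and establishes this relation. Section \ref{sec:proof} contains the proof of Theorem \ref{main}, and Section \ref{sec:quad} that of its consequences. Constants $c,C>0$ depend only on $N$ and on the parameters fixed in the statement at hand. We write $x=(x',x_N)$ and $\hat x=x/|x|$, and $e_1,\dots,e_N$ is the standard basis.

\section{Polarization and the porous medium equation}\label{sec:tools}

\subsection{Basic facts}

We use three standard results; see \cite{BrSo}. First, $|E^H\Delta F^H|\leq|E\Delta F|$. Second, polarization does not increase the perimeter. Third, $\PP(E)$ contains $B$ and also the Schwarz symmetral of $E$. The latter is obtained by replacing each slice $E\cap\{x_N=z\}$ by the centered $(N-1)$-dimensional ball of the same measure.

The first result implies that
\begin{equation}\label{eq:dist}
\dist(G,\PP(E))\leq\dist(F,\PP(E))\qquad\text{if}\ G\in\PP(F)\,.
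\end{equation}
Hence the relation $F\in\PP(E)$ is transitive, and it is preserved when both sets pass to a limit.

For $\nu\in\Sph^{N-1}$ and $h\in\R$ let $H=H_{\nu,h}:=\{x\cdot\nu<h\}$. The set $F^H$ arises from $F$ by moving
$$
M:=\{y\in F\setminus H:\ \sigma y\notin F\}
$$
to $\sigma M$. For fixed $y$, the map $(\nu,h)\mapsto x=\sigma y$ on $\{h<y\cdot\nu\}$ is a system of polar coordinates around $y$, and
\begin{equation}\label{eq:polar}
|y|^2-|x|^2=2h\,|x-y|\,,\qquad dx=2\,|x-y|^{N-1}\,d\nu\,dh\,.
\end{equation}

Polarizations with $h>0$ fix all balls centered at the origin, so they do not increase $|F\Delta B|$. For bounded $E$, let $\PP_+(E)$ be the closure of the collection of its iterated polarizations with $h>0$. Its members lie in a common ball, and it is compact. If $E$ has finite perimeter, this is the compactness theorem for $BV$. In general, total boundedness follows by approximation and the contraction property.

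\subsection{Moments}

For bounded $F\in\M$ we use, as in \cite{BDV}, the quantity
$$
D[F]:=\int_F|x|\,dx-\int_B|x|\,dx=\int_{F\Delta B}\big||x|-1\big|\,dx\,.
$$
It satisfies
\begin{equation}\label{eq:D}
|F\Delta B|\leq C\,D[F]^{1/2}\,,\qquad D[F]-D[F^H]=\int_M(|y|-|\sigma y|)\,dy\,,
\end{equation}
and the last integrand is positive if $h>0$. For a bounded function $Y$ on the sphere we put
$$
\langle F,Y\rangle:=\int_{\R^N}(\1_F-\1_B)(x)\,Y(\hat x)\,dx\,.
$$
Note that $\langle K_\phi,Y\rangle=\int\phi Y$, $|K_\phi\Delta K_{\tilde\phi}|=\|\phi-\tilde\phi\|_1$ and $D[K_\phi]\leq C\|\phi\|_\infty^2$.

Let $P_\ell$ be the Gegenbauer polynomial of degree $\ell$ with $P_\ell(1)=1$ and
\begin{equation}\label{eq:gegenbauer}
\frac{1-z^2}{N-1}\,P_\ell''-zP_\ell'=-\mu_\ell P_\ell\,,\qquad\mu_\ell:=\frac{\ell(\ell+N-2)}{N-1}\,.
\end{equation}
On $[-1,1]$ one has $|P_\ell|\leq1$ and $|P_\ell'|\leq\ell^2$. For $\ell\geq2$ one has $|P_\ell'|<P_\ell'(1)$ on $(-1,1)$; see \cite[Sec.~7.33]{Sz}. We set $Y_\ell(\omega):=P_\ell(\omega_N)$ and
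$$
m_\ell[F,e]:=\langle F,P_\ell(e\cdot\omega)\rangle\,,\qquad m_\ell[F]:=\max_{e\in\Sph^{N-1}}|m_\ell[F,e]|\leq|F\Delta B|\,.
$$
The functions $P_\ell(e\cdot\omega)$ span the spherical harmonics of degree $\ell$. Therefore every such harmonic $Y$ satisfies $|\langle F,Y\rangle|\leq C_\ell\,m_\ell[F]\,\|Y\|_\infty$.

\subsection{A flow made of symmetrizations}

Consider bodies of revolution
$$
G_t=\{x:\ z_-(t)<x_N<z_+(t),\ |x'|^2<w(t,x_N)\}\in\M\,,\qquad0\leq t\leq T\,.
$$
With $n:=(N-1)/2$ and primes on functions denoting spatial derivatives, we let them evolve by
\begin{equation}\label{eq:pme}
\partial_tw=\xi w'+n^{-1}w\,\xi'\,,\qquad\xi:=z+\tfrac12w'\,.
\end{equation}
Equivalently, $\partial_t(w^n)=(w^n\xi)'$. This is the one-dimensional porous medium equation in self-similar variables. Its stationary Barenblatt solution $w=1-z^2$ describes $B$.

\begin{lemma}\label{tilt}
Let $z_\pm$ be smooth and let $w$ be a solution of \eqref{eq:pme} that is positive between $z_-$ and $z_+$, smooth up to these curves, and satisfies $w=0\neq w'$ on them. Then $G_T\in\PP(G_0)$.
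\end{lemma}

\begin{proof}
Extend $w$ smoothly to $[0,T]\times\R$ so that it is negative outside $[z_-,z_+]$. All sets below lie in a fixed ball. The error terms are uniform there and in $t$, but may depend on $w$.

Write $x=(x_1,x'',z)$ and rotate $G_t$ by a small angle $\delta$ in the $(x_1,z)$-plane. The rotated body is given by
$$
(x_1\cos\delta+z\sin\delta)^2+|x''|^2<w(t,z\cos\delta-x_1\sin\delta)\,.
$$
By Taylor's formula, with all functions evaluated at $(t,z)$, this reads
$$
(1-\delta^2\xi')\,x_1^2+2\delta\xi x_1+|x''|^2<w-\delta^2z\xi+O(\delta^3)\,.
$$
After completing the square, the right side becomes $w+\frac12\delta^2\xi w'+O(\delta^3)$. Thus each slice lies between two ellipsoids. Computing their volumes, we find that the Schwarz symmetral of the rotated body is $\{|x'|^2<\tilde w(x_N)\}$ with
$$
\tilde w=w+\tfrac12\delta^2\big(\xi w'+n^{-1}w\,\xi'\big)+O(\delta^3)\,.
$$
If $\tilde w(z)$ or $w(t+\delta^2/2,z)$ is positive, then $z$ is within $O(\delta^2)$ of $[z_-(t),z_+(t)]$. There \eqref{eq:pme} holds up to $O(\delta^2)$, so the two numbers differ by $O(\delta^3)$. Since zero is a regular value of $|x'|^2-w$, the symmetral differs from $G_{t+\delta^2/2}$ by a set of measure $O(\delta^3)$.

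By \eqref{eq:dist}, $\dist(G_t,\PP(G_0))$ grows by at most $O(\delta^3)$ in a time step $\delta^2/2$. We add up $2T/\delta^2$ such steps and let $\delta\to0$.
\end{proof}

\begin{proposition}\label{flow}
There is an $s_0>0$ with the following property. Let $0<s\leq s_0$ and let $g:\R\to\R$ satisfy $\Lip g\leq2s$ and $G:=\{|x|^2<g(x_N)\}\in\M$. Then for every $T\geq1$ there is a smooth zonal $\phi$ with $K_\phi\in\PP(G)$ such that, for all $k\geq0$ and $\ell\geq1$,
\begin{equation}\label{eq:flow}
\|\phi\|_{C^k}\leq C_k\,s\,,\qquad\Big|\int\phi Y_\ell-e^{-\mu_\ell T}\langle G,Y_\ell\rangle\Big|\leq C_\ell\,s^2\,.
\end{equation}
\end{proposition}

\begin{proof}
We pass to Lagrangian coordinates, a classical device for this equation \cite{Va}.

\emph{The initial datum.} Since $|G|=|B|$, the function $g$ takes the value $1$ in $[-1,1]$. Hence $w_0:=g-z^2$ is positive exactly on an interval $(z_-,z_+)$ with $z_\pm=\pm1+O(s)$. The function $w_0-(z_+-z)(z-z_-)$ vanishes at $z_\pm$ and has Lipschitz constant $O(s)$, so
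$$
w_0=(1+O(s))(z_+-z)(z-z_-)\qquad\text{on}\ (z_-,z_+)\,.
$$
Define $Z_0:[-1,1]\to[z_-,z_+]$ by
$$
\int_{z_-}^{Z_0(\zeta)}w_0^n\,dz=\int_{-1}^\zeta(1-r^2)^n\,dr\,.
$$
For $\zeta\leq0$ this gives $Z_0-z_-=(1+O(s))(1+\zeta)$. Since the total integrals agree, we also get $z_+-Z_0=(1+O(s))(1-\zeta)$ for $\zeta\geq0$. Therefore
$$
u_0:=Z_0'=\big((1-\zeta^2)/w_0(Z_0)\big)^n=1+O(s)\,.
$$
The set $G$ is the image of $B$ under the volume-preserving map
\begin{equation}\label{eq:map}
(x',\zeta)\mapsto\big(u(\zeta)^{-1/(N-1)}x',\,Z(\zeta)\big)
\end{equation}
with $(u,Z)=(u_0,Z_0)$.

From now on we use only this representation and the bounds $u_0-1=O(s)$, $Z_0-\zeta=O(s)$. We may assume that $u_0$ is smooth on $[-1,1]$. Otherwise we approximate it, locally uniformly in $(-1,1)$, by smooth functions with the same bounds. The corresponding sets converge to $G$, and the conclusion passes to the limit by \eqref{eq:dist} and the Arzel\`a--Ascoli theorem.

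\emph{The evolution.} Consider
\begin{equation}\label{eq:u}
\partial_tu=-\frac{(1-\zeta^2)p''-(N+3)\zeta p'}{N+1}+p-u\,,\qquad p:=u^{-(N+1)/(N-1)}\,,
\end{equation}
with $u(0)=u_0$. The numerator is the Laplacian of $p$, regarded as a zonal function on $\Sph^{N+3}$. Thus $v=u-1$ is to solve
$$
\partial_tv=\Div(\alpha(u)\nabla v)-\beta(u)\,v\qquad\text{on}\ \Sph^{N+3}\,,
$$
where $\alpha$ and $\beta$ are smooth and positive near $u=1$. The maximum principle keeps $|v|\leq Cs$, so this equation is uniformly parabolic.

By the standard theory of such equations \cite[Chs.~III--V]{LSU}, there is a unique global smooth solution. The De Giorgi--Nash and Schauder estimates bound each of its derivatives for $t\geq1/2$, independently of the derivatives of $u_0$. Regarding the equation as linear in $v$, we then get $\|v(t)\|_{C^k}\leq C_ks$ for $t\geq1$. The solution is zonal by uniqueness. A smooth zonal function is a smooth function of $\zeta\in[-1,1]$, with $C^k$ norm controlled by the $C^{2k}$ norm on the sphere. So the same bounds hold in the variable $\zeta$.

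Define $Z$ by $Z(0)=Z_0$ and
\begin{equation}\label{eq:Z}
\partial_tZ+Z=\zeta p-\frac{(1-\zeta^2)p'}{N+1}=-\frac{\big((1-\zeta^2)^{n+1}p\big)'}{(N+1)(1-\zeta^2)^n}\,.
\end{equation}
Differentiating and using \eqref{eq:u}, we find $\partial_t(Z'-u)=-(Z'-u)$, so $Z'=u$. Moreover, $\int Z\,(1-\zeta^2)^n\,d\zeta$ is proportional to $e^{-t}$. Hence $Z-\zeta=O(s)$ for all times.

Let $G_t$ be the image of $B$ under \eqref{eq:map}. Its profile is given by $w(t,Z)=(1-\zeta^2)u^{-1/n}$. By the chain rule, the right side of \eqref{eq:Z} equals $-\frac12w'(t,Z)$, so $\partial_tZ=-\xi(t,Z)$. Since $w(t,Z)^nZ'$ is independent of $t$, the continuity equation $\partial_t(w^n)=(w^n\xi)'$ holds. Lemma \ref{tilt} gives $G_T\in\PP(G)$. At time $T\geq1$ the map \eqref{eq:map} is $O(s)$-close to the identity in every $C^k$. Thus $G_T=K_\phi$ with a zonal $\phi$ satisfying the first bound in \eqref{eq:flow}.

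\emph{The moments.} We have $\frac12w^nw'=(w^{n+1})'/(N+1)$, and the mean of $|x'|^2$ over a slice is $\frac{N-1}{N+1}w$. Integrating by parts and using \eqref{eq:gegenbauer}, we obtain
\begin{align*}
\frac d{dt}\int_{G_t}P_\ell(x_N)\,dx&=\int_{G_t}\Big(\frac{|x'|^2}{N-1}P_\ell''(x_N)-x_NP_\ell'(x_N)\Big)dx\\
&=\int_{G_t}\Big(-\mu_\ell P_\ell(x_N)+\frac{|x|^2-1}{N-1}P_\ell''(x_N)\Big)dx\,.
\end{align*}
We subtract the same identity for the stationary solution $B$. Since $G_t\Delta B$ lies within $O(s)$ of the unit sphere, the last term contributes $O(s^2)$. Replacing $P_\ell(x_N)$ by $Y_\ell(\hat x)$ on $G_t\Delta B$ also costs $O(s^2)$. Integration in $t$ gives the second bound in \eqref{eq:flow}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Step 0}

We first note that the asymmetry can be lowered to any prescribed value.

\begin{lemma}\label{step0}
If $E\in\M$ is bounded and $0<a\leq A[E]$, then $\PP(E)$ contains a bounded set with asymmetry $a$.
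\end{lemma}

\begin{proof}
Since $B\in\PP(E)$, finitely many polarizations and isometries bring the asymmetry below $a$. Along the way we meet a bounded $F$ and a half-space $H=H_{\nu,h_0}$ with $A[F]\geq a>A[F^H]$. The set $F^{H_{\nu,h}}$ depends continuously on $h$ and tends to $F$ as $h\to\infty$. The intermediate value theorem gives the claim.
\end{proof}

\subsection{Step 1}

By \eqref{eq:D} one always has $D\geq cA^2$. We now achieve the reverse inequality while losing only half of the asymmetry.

\begin{proposition}\label{step1}
There are $a_1,C>0$ such that for every bounded $E\in\M$ and every $0<a\leq\min\{a_1,A[E]\}$ there is a bounded $F\in\PP(E)$ with
$$
A[F]\geq a/2\,,\qquad D[F]\leq Ca^2\,,\qquad\int_F\hat x\,dx=0\,.
$$
\end{proposition}

\begin{proof}
By Lemma \ref{step0} and a translation we may assume that $A[E]=a$ and $|E\Delta B|=2|B|a$. Then every $F\in\PP_+(E)$ satisfies
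\begin{equation}\label{eq:near}
|F\setminus B|=|B\setminus F|\leq|B|a\,.
\end{equation}
Let $\kappa:=1/(2N)$ and let $L\geq16|B|$ be a constant to be chosen. Let $F$ maximize
$$
\Psi[F]:=\big(L+a^{-2}D[F]\big)^{-\kappa}+2L^{-\kappa}a^{-1}A[F]
$$
over the compact set $\PP_+(E)$. From $\Psi[F]\geq\Psi[E]\geq2L^{-\kappa}$ we get $A[F]\geq a/2$.

We claim that $d:=a^{-2}D[F]<L$ if $L$ is large. Suppose that $d\geq L$. Maximality and the convexity of $t\mapsto(L+t)^{-\kappa}$ give, whenever $h>0$,
\begin{equation}\label{eq:max}
\kappa\,(2d)^{-1-\kappa}a^{-2}\big(D[F]-D[F^H]\big)\leq2L^{-\kappa}a^{-1}\big(A[F]-A[F^H]\big)\,.
\end{equation}
Put $\rho:=da/(16|B|)\geq a$. We shall show that, with constants independent of $L$,
\begin{align}
\int_{\Sph^{N-1}}\int_\rho^\infty\big(D[F]-D[F^H]\big)\frac{dh}h\,d\nu&\geq c\,a^2d\,,\label{eq:gain}\\
\int_{\Sph^{N-1}}\int_\rho^\infty\big(A[F]-A[F^H]\big)\frac{dh}h\,d\nu&\leq C\,a\,d^{-\kappa}\,.\label{eq:loss}
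\end{align}
Together with \eqref{eq:max} these imply $L^\kappa\leq C$, which is false for large $L$.

To prove \eqref{eq:gain} we use the coordinates \eqref{eq:polar}. For $|x|<|y|$ we have $h\geq(|y|-|x|)/2$ and
$$
\frac{|y|-|x|}{2h\,|x-y|^{N-1}}=\frac1{(|x|+|y|)\,|x-y|^{N-2}}\geq(2|y|)^{1-N}\,.
$$
By \eqref{eq:D}, the left side of \eqref{eq:gain} is therefore at least the integral of $(2|y|)^{1-N}$ over all pairs $x\notin F$, $y\in F$ with $|y|-|x|>2\rho$.

A point $y\in F$ with $t:=|y|-1\geq4\rho$ can be paired with every $x\in(1+t/2)B\setminus(B\cup F)$. By \eqref{eq:near}, these $x$ have measure at least $ct|y|^{N-1}$. A point $x\notin F$ with $t:=1-|x|\geq4\rho$ can be paired with almost every $y\in(F\cap B)\setminus(1-t/2)B$. These $y$ have measure at least $ct$. So the integral is at least
$$
c\int_{(F\Delta B)\cap\{||x|-1|\geq4\rho\}}\big||x|-1\big|\,dx\geq c\big(D[F]-8|B|a\rho\big)=\frac c2\,a^2d\,.
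$$

To prove \eqref{eq:loss}, let $B+z$ be a ball that realizes $A[F^H]$. Then $|B\Delta(B+z)|\leq4|B|a$, so $|z|\leq C_0a$ for small $a$. Using this ball as a competitor for $F$, we get
$$
|B|\big(A[F]-A[F^H]\big)\leq|\{y\in M:\ y\notin B+z,\ \sigma y\in B+z\}|\leq|\{y\in V\setminus H:\ \sigma y\in U\}|\,,
$$
where $U:=(1+C_0a)B\setminus F$ and $V:=F\setminus(1-C_0a)B$. These two sets do not depend on $H$ and have measure at most $Ca$.

Fix $y\in V$, so that $|y|\geq1/2$. Let $q:=2N/(2N-1)$ and $\gamma:=(N-1)/(2N-1)$. By H\"older's inequality and \eqref{eq:polar},
$$
\iint_{\rho<h<y\cdot\nu}\1_U(\sigma y)\,\frac{dh}h\,d\nu\leq C|U|^\kappa\Big(\int_\rho^\infty\frac{dh}{h^q}\int_{\Sph^{N-1}}\frac{d\nu}{|y\cdot\nu-h|^\gamma}\Big)^{1/q}.
$$
The inner integral is bounded, because $|\{\nu:|y\cdot\nu-h|<t\}|\leq C\sqrt t$ and $\gamma<1/2$. Hence the right side is at most $C(a/\rho)^\kappa\leq Cd^{-\kappa}$. Integration over $y\in V$ proves \eqref{eq:loss}, and with it the claim.

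Finally, we move the origin to a minimum point of $z\mapsto\int_F|x-z|\,dx$. This does not increase $D[F]$ and yields $\int_F\hat x\,dx=0$.
\end{proof}

\subsection{Step 2}

Here the asymmetry is converted into a moment of bounded degree. If all such moments of $F$ are small, then $F\setminus B$ and $B\setminus F$ must be interlaced on the sphere. In that case some polarization moves a substantial mass over a short distance, and no translation of the ball can imitate this effect.

\begin{proposition}\label{step2}
There are $a_2,\theta,C>0$ and an integer $\ell_0$ such that for every bounded $E\in\M$ and every $0<a\leq\min\{a_2,A[E]\}$ there is a bounded $F'\in\PP(E)$ with
$$
D[F']\leq Ca^2\qquad\text{and}\qquad\max_{2\leq\ell\leq\ell_0}m_\ell[F']\geq\theta a\,.
$$
\end{proposition}

\begin{proof}
Let $F$ be the set from Proposition \ref{step1}. Our candidates for $F'$ are $F$ and the sets $F^H$ with $h>0$. All of them satisfy $D[F']\leq Ca^2$ and $|F'\Delta B|\leq Ca$. Suppose that all of them violate the second inequality.

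We shall choose small numbers $\tau$, $\eta$ and $a_2$, in this order; the constants $c,C$ do not depend on them. Let $\Pi$ be the orthogonal projection onto the spherical harmonics of degree at most one. Given $\eta$, we can fix $\ell_0$ and $\theta$ so that
\begin{equation}\label{eq:weak}
|\langle F',Y-\Pi Y\rangle|\leq\eta\,a\Lip Y
\end{equation}
for all candidates $F'$ and all Lipschitz functions $Y$. Indeed, by Jackson's theorem $Y$ is uniformly within $C\ell_0^{-1}\Lip Y$ of a polynomial of degree at most $\ell_0$. So the left side is at most $(C/\ell_0+C_{\ell_0}\theta)\,a\Lip Y$. Note also that $\langle F,\Pi Y\rangle=0$, by the centering of $F$.

\emph{Many close pairs.} The sets $U:=B\setminus F$ and $V:=F\setminus B$ have equal measure, which is at least $|B|a/2$. Let $U'$ and $V'$ be their parts in the shell $\{||x|-1|\leq La\}$. Since $D[F]\leq Ca^2$, we can fix $L$, depending only on $N$, so that $|U\setminus U'|+|V\setminus V'|\leq|B|a/8$.

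Let $\chi(\omega,\omega'):=c_\tau(1-|\omega-\omega'|/\tau)_+$, normalized to have integral one in $\omega$. Thus $c_\tau\leq C\tau^{1-N}$. For a set $X$ put $f_X(\omega):=\int_X\chi(\omega,\hat x)\,dx$. By \eqref{eq:weak} we have $|f_U-f_V|\leq C\eta a\tau^{-N}$. For $\eta$ small compared with $\tau^N$ it follows that
$$
\int\min\{f_{U'},f_{V'}\}\,d\omega\geq|U|-\|f_U-f_V\|_1-|B|a/8\geq|B|a/4\,.
$$
By the Cauchy--Schwarz inequality, $\int f_{U'}f_{V'}\geq ca^2$. Consequently, the pairs $(x,y)\in U'\times V'$ with $|\hat x-\hat y|\leq2\tau$ have measure at least $ca^2\tau^{N-1}$.

The pairs with $|\hat x-\hat y|\leq c_1\tau$ have measure at most $C(La)^2(c_1\tau)^{N-1}$. We discard them, with a small $c_1$ depending only on $N$. For small $a$ there remains a set $S\subset U'\times V'$ with $|S|\geq ca^2\tau^{N-1}$ on which $c\tau\leq|x-y|\leq3\tau$.

\emph{A good half-space.} By \eqref{eq:polar}, each pair in $S$ is exchanged by a reflection with $0<h\leq Ca/\tau$. Writing $M_0:=\{y\notin H:(\sigma y,y)\in S\}\subset M$, we have
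$$
\int_{\Sph^{N-1}}\int_0^{Ca/\tau}|M_0|\,dh\,d\nu=\iint_S\frac{dx\,dy}{2\,|x-y|^{N-1}}\geq ca^2\,.
$$
We can therefore fix $\nu$ and $0<h\leq Ca/\tau$ with $|M_0|\geq ca\tau$.

Let $Y(\omega):=f(\omega\cdot\nu)$, where $f$ is odd and $f(t)=\min\{t,(4\tau-t)_+\}$ for $t\geq0$. Then $Y(\hat y)\geq0$ on $M$. On $M_0$ we have $y\cdot\nu=h+|y-\sigma y|/2$, so $Y(\hat y)\geq c\tau$ there for small $a$. Moreover, $\sigma y\cdot\nu\leq h$ on $M$, so $Y(\widehat{\sigma y})\leq2h$ unless $|\sigma y|<1/2$. Since $\sigma y\notin F$, the exceptional points have measure at most $2D[F]$. Finally, $|M|=\frac12|F\Delta F^H|\leq Ca$. Altogether,
$$
\langle F,Y\rangle-\langle F^H,Y\rangle=\int_M\big(Y(\hat y)-Y(\widehat{\sigma y})\big)\,dy\geq ca\tau^2-Ca^2/\tau\,.
$$
On the other hand, $\Lip Y\leq1$ and $\Pi Y=b\,\omega\cdot\nu$ with
$$
|b|\leq C\int|f(\omega\cdot\nu)|\,|\omega\cdot\nu|\,d\omega\leq C\tau^3\,.
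$$
By \eqref{eq:weak}, the same difference is thus at most $2\eta a+Ca\tau^3$. We arrive at
$$
c\tau^2\leq C\tau^3+2\eta+Ca/\tau\,,
$$
which is false if $\tau$, then $\eta$, and then $a_2$ are small enough.
\end{proof}

\subsection{Step 3}

Next we smooth a set while keeping track of its moments. For $T\geq1$ and $e\in\Sph^{N-1}$ we define the zonal function
$$
\Phi_{F,e,T}:=\sum_{\ell\geq2}\exp(-\mu_\ell T)\,m_\ell[F,e]\,\frac{Y_\ell}{\|Y_\ell\|_2^2}\,.
$$
The $C^k$ norms of $Y_\ell/\|Y_\ell\|_2^2$ grow polynomially in $\ell$, so $\|\Phi_{F,e,T}\|_{C^k}\leq C_k|F\Delta B|$.

\begin{proposition}\label{step3}
Given $k\geq0$, $\eta>0$ and $\Lambda\geq1$, there is an $a_3>0$ with the following property. Let $0<a\leq a_3$ and let $F\in\M$ be bounded with $D[F]\leq\Lambda a^2$. Then for every $e\in\Sph^{N-1}$ and $T\geq1$ there is a smooth zonal $\phi$ with
$$
K_\phi\in\PP(F)\qquad\text{and}\qquad\|\phi-\Phi_{F,e,T}\|_{C^k}\leq\eta a\,.
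$$
\end{proposition}

\begin{proof}
After a rotation, $e=e_N$. Let $s:=La$, where $L$ is a large constant and $a$ is so small that $s\leq\min\{s_0,1\}$. We call $H_{\nu,h}$ admissible if it contains the segment from $-se_N$ to $se_N$, that is, if $h>s|\nu_N|$. By \eqref{eq:polar}, the half-space whose polarization moves $y$ to $x$ is admissible exactly when
\begin{equation}\label{eq:adm}
|y|^2-|x|^2>2s\,|x_N-y_N|\,.
\end{equation}
Let $G$ minimize $D$ over the closure of the collection of iterated admissible polarizations of $F$. This closure is a compact subset of $\PP_+(F)$.

By \eqref{eq:D}, $G^H=G$ for every admissible $H$. In view of \eqref{eq:polar}, the pairs $x\notin G$, $y\in G$ that satisfy \eqref{eq:adm} form a null set. Since \eqref{eq:adm} is an open condition, it fails for all $x\in\supp(1-\1_G)$ and $y\in\supp\1_G$, where we mean essential supports. Thus
$$
g(z):=\sup\big\{|y|^2-2s|y_N-z|:\ y\in\supp\1_G\big\}
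$$
satisfies $|x|^2\leq g(x_N)$ almost everywhere in $G$ and $|x|^2\geq g(x_N)$ almost everywhere outside $G$. So $G=\{|x|^2<g(x_N)\}$, and clearly $\Lip g\leq2s$.

To compare the moments of $F$ and $G$, let $\lambda(x):=x_N/\max\{|x|,1\}$. Condition \eqref{eq:adm} implies
$$
|\lambda(y)-\lambda(x)|\leq\frac{|y_N-x_N|}{|y|}+(|y|-|x|)\leq\frac2s\,(|y|-|x|)\,.
$$
Hence an admissible polarization changes the integral of $P_\ell(\lambda(x))$ over the set by at most $2\ell^2/s$ times the decrease of $D$. These decreases add up to at most $D[F]$. Since also $|\lambda(x)-\hat x_N|\leq||x|-1|$, we conclude that
$$
|\langle G,Y_\ell\rangle-\langle F,Y_\ell\rangle|\leq4\ell^2D[F]/s\leq4\ell^2\Lambda a/L\,.
$$
We fix $L$ so large that this implies $\|\Phi_{G,e,T}-\Phi_{F,e,T}\|_{C^k}\leq\eta a/2$ for all $T\geq1$.

Now let $\phi$ be given by Proposition \ref{flow}, and let $bY_1$ be its component of degree one. Then $b=O(a)$. Translating $K_\phi$ by $-be_N$ changes $\phi$ by $-bY_1+O(a^2)$ in every $C^i$. After this translation, the zonal function $\phi-\Phi_{G,e,T}$ is $O(a)$ in every $C^i$, and each of its coefficients with respect to the $Y_\ell$ is $O(a^2)$. By the first property, the terms beyond a fixed large degree contribute at most $\eta a/4$ to its $C^k$ norm. By the second, so do the remaining terms if $a$ is small.
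\end{proof}

\subsection{Step 4}

It remains to pass from the unknown degree in Proposition \ref{step2} to a prescribed odd degree.

\begin{lemma}\label{create}
Let $\ell\geq2$ and let $j\geq3$ be odd. There is a $\gamma>0$ such that for every sufficiently small $b\neq0$ there is an $H=H_{\nu,h}$ with $h>0$ and $m_j[(K_{bY_\ell})^H]\geq\gamma|b|$.
\end{lemma}

\begin{proof}
If $\ell=j$, we take a half-space containing the body. Let $\ell\neq j$. After a rotation the body is $K=K_{bY}$, where
$$
Y(\omega)=P_\ell(\omega_N\cos\delta+\omega_1\sin\delta)
$$
and $\delta$ is a small angle with the sign of $b$. Take $\nu=e_1$ and $h=rb\delta$ with a constant $r>0$, and write $\bar\omega:=\omega-2\omega_1e_1$.

The reflected body $\sigma K$ is described by the function $bY(\bar\omega)+2h\omega_1+O(b^2)$. Up to a set of measure $O(b^2)$, the set $K^H$ is described by the minimum of this function and $bY$ on $\{\omega_1>0\}$, and by their maximum on $\{\omega_1<0\}$. The function $X(\omega):=\omega_1P_j'(\omega_N)$ is an infinitesimal rotation of $Y_j$, hence a spherical harmonic of degree $j$. Since $\langle K,X\rangle=0$, we find
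\begin{align*}
-\langle K^H,X\rangle&=2\int_{\omega_1>0}\big(bY(\omega)-bY(\bar\omega)-2h\omega_1\big)_+X\,d\omega+O(b^2)\\
&=4b\delta\Big(\int_{\omega_1>0}\omega_1^2\,\big(P_\ell'(\omega_N)-r\big)_+P_j'(\omega_N)\,d\omega+O(\delta)\Big)+O(b^2)\,.
\end{align*}
For $r$ slightly below $P_\ell'(1)$, the set $\{z\in[-1,1]:P_\ell'(z)>r\}$ is non-empty and close to $\{-1,1\}$. As $j$ is odd, $P_j'$ is positive there. So the last integral is positive, and it suffices to fix $|\delta|$ small.
\end{proof}

\begin{proposition}\label{step4}
Let $k\geq0$ and let $j\geq3$ be odd. There are $c,C>0$ such that for every $E\in\M$ and every $0<a\leq cA[E]$ there is a zonal $\phi$ with
$$
K_\phi\in\PP(E)\,,\qquad\|\phi\|_{C^k}\leq Ca\,,\qquad\Big|\int\phi Y_j\Big|\geq ca\,.
$$
\end{proposition}

\begin{proof}
It suffices to treat bounded $E$. The general case then follows by approximation, using the result with $k+1$ in place of $k$, the Arzel\`a--Ascoli theorem and \eqref{eq:dist}. Since $A\leq1$, we may assume that $a$ is as small as we please.

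Let $F$ be the set from Proposition \ref{step2}. Then $m_i[F]\leq Ca$ for all $i$. Let $\gamma$ be a constant for which Lemma \ref{create} holds for all $2\leq\ell\leq\ell_0$.

We first isolate a single harmonic. Put $\theta_{\ell_0}:=\theta$ and proceed downwards in $\ell$. Given $\theta_\ell$, choose $T_\ell\geq1$ so large that
$$
C\sum_{i>\ell}\exp(-\mu_iT_\ell)\,\frac{\|Y_i\|_1}{\|Y_i\|_2^2}\leq\beta_\ell:=\frac\gamma6\,\frac{\theta_\ell\exp(-\mu_\ell T_\ell)}{\|Y_\ell\|_2^2}\,.
$$
Then choose $0<\theta_{\ell-1}\leq\theta_\ell$ with $\theta_{\ell-1}\sum_{2\leq i<\ell}\|Y_i\|_1/\|Y_i\|_2^2\leq\beta_\ell$.

By Proposition \ref{step2} there is a smallest $\ell\in[2,\ell_0]$ with $m_\ell[F]\geq\theta_\ell a$. Let $e$ attain the maximum in $m_\ell[F]$ and let $bY_\ell$ be the term of degree $\ell$ in $\Phi_{F,e,T_\ell}$. Then $ca\leq|b|\leq Ca$. The sum of the lower terms and the sum of the higher terms each have $L^1$ norm at most $\beta_\ell a\leq\gamma|b|/6$. Proposition \ref{step3} therefore gives $K_{\phi_1}\in\PP(F)$ with
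$$
\|\phi_1-bY_\ell\|_1\leq\gamma|b|/2\,,\qquad\|\phi_1\|_\infty\leq Ca\,.
$$

Let $H$ be the half-space from Lemma \ref{create} and let $F_1:=(K_{\phi_1})^H$. Since polarization is a contraction, $m_j[F_1]\geq\gamma|b|/2\geq ca$. Also $D[F_1]\leq D[K_{\phi_1}]\leq Ca^2$. We apply Proposition \ref{step3} to $F_1$, with $T=1$, a small $\eta$ and a direction attaining $m_j[F_1]$. This gives the desired $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $a:=R\epsilon$, with a large constant $R$ to be fixed below. Let $F=K_{\phi_0}\in\PP(E)$ be given by Proposition \ref{step4} with $j=3$ and $k=0$. Then $D[F]\leq Ca^2$. Since $\phi_0$ is zonal, the Funk--Hecke formula gives
$$
m_\ell[F,e]=P_\ell(e\cdot e_N)\int\phi_0Y_\ell\,.
$$
The polynomial $P_2$ vanishes at $\pm N^{-1/2}$, while the odd polynomial $P_3$ does not. We choose $e$ with $e\cdot e_N=\pm N^{-1/2}$ and $m_3[F,e]>0$. Then for all $T\geq1$,
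$$
\big\|\Phi_{F,e,T}-b\exp(-\mu_3T)\,Y_3\big\|_{C^k}\leq Ca\exp(-\mu_4T)\,,
$$
where $b\geq ca$ and the constants do not depend on $R$.

Define $T$ by $b\exp(-\mu_3T)=\epsilon$, so that $\exp(\mu_3T)\geq cR$. The right side above is then at most $C\epsilon R^{1-\mu_4/\mu_3}$. We fix $R$ so large that this is at most $\eta\epsilon/2$ and that $T\geq1$. Proposition \ref{step3}, with $\eta/(2R)$ in place of $\eta$, provides a smooth zonal $\phi$ with
$$
K_\phi\in\PP(F)\subset\PP(E)\qquad\text{and}\qquad\|\phi-\epsilon Y_3\|_{C^k}\leq\eta\epsilon\,.
$$
All conditions imposed on $a=R\epsilon$ hold if $\epsilon\leq c_{N,k,\eta}A[E]$ with a small enough constant.
\end{proof}

\section{Quadratic remainders}\label{sec:quad}

\subsection{Proof of the criterion}

We first record that for small $\phi$,
\begin{equation}\label{eq:asym}
2|B|\,A[K_\phi]\geq\Big|\int\phi Y_3\Big|-C\|\phi\|_\infty^2\,.
\end{equation}
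Indeed, an optimal ball $B+z$ has $|z|\leq C\|\phi\|_\infty$. It equals $K_{\phi_z}$ with $\phi_z=z\cdot\omega+O(|z|^2)$ in every $C^k$, and $\|\phi-\phi_z\|_1\geq|\int(\phi-\phi_z)Y_3|$.

\begin{proof}[Proof of Theorem \ref{criterion}]
By \eqref{eq:taylor} and \eqref{eq:asym}, (i) implies (ii). Clearly (ii) implies (iii).

Assume (iii). The form $Q$ is non-negative, since $B$ minimizes $\F$, and it is invariant under $O(N)$. Let $\Pi_\ell$ be the projection onto the spherical harmonics of degree $\ell$. By Schur's lemma, $Q[\phi]=\sum_\ell q_\ell\|\Pi_\ell\phi\|_2^2$ for polynomials $\phi$, with $q_\ell\geq0$. Applying \eqref{eq:taylor} to $\phi_z$ shows that $q_1=0$. Polynomials are dense in $C^k$, so (iii) implies that $q_j>0$ for some odd $j\geq3$. By density again, $Q[\phi]\geq q_j\|\Pi_j\phi\|_2^2$ for all $\phi$.

Let $E\in\M$ with $A[E]>0$ and put $a:=\vartheta A[E]\leq\vartheta$. With $\phi$ from Proposition \ref{step4},
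$$
\F[E]-\F[B]\geq\F[K_\phi]-\F[B]\geq c\,q_ja^2-o(a^2)\,,
$$
where the error term is uniform in $E$. For a sufficiently small $\vartheta>0$ this proves (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cubic}]
Since $K_{-\epsilon Y_3}=-K_{\epsilon Y_3}$, the function $\epsilon\mapsto\F[K_{\epsilon Y_3}]-\F[B]$ is even. If $Q[Y_3]$ were zero, this function would be $o(|\epsilon|^3)$. By \eqref{eq:asym}, that contradicts the cubic bound. So Theorem \ref{criterion} applies.
\end{proof}

\subsection{Nonlinear energies}

Let $\Gamma(p)=g(|p|)$ be a smooth function on $\R^N$ with $\Gamma(0)=0$ whose Hessian lies between two positive multiples of the identity. Let $W$ be a smooth convex function on $\R$ with bounded second derivative, $W(0)=0$ and $W'(0)<0$. Put
$$
\F[E]:=\inf\Big\{\int_{\R^N}\big(\Gamma(\nabla u)+W(u)\big)dx:\ u\in H^1(\R^N),\ u=0\ \text{a.e. outside}\ E\Big\}.
$$
The choice $\Gamma(p)=|p|^2/2$, $W(u)=-u$ gives the torsion problem treated in \cite{BDV}. In the following generality the result seems to be new.

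\begin{proposition}\label{example}
There is a $c>0$, depending on $N$, $\Gamma$ and $W$, such that $\F[E]\geq\F[B]+c\,A[E]^2$ for all $E\in\M$.
\end{proposition}

\begin{proof}
The infimum is attained by a unique function $u$, and $u\geq0$. Polarizing the superlevel sets of $u$ preserves both integrals \cite{BrSo} and produces a function vanishing outside $E^H$. Thus $\F[E^H]\leq\F[E]$. If $E_i\to E$, the minimizers are bounded in $H^1$. A subsequence converges weakly in $H^1$ and strongly in $L^1$ to a function vanishing outside $E$, and convexity gives $\F[E]\leq\liminf\F[E_i]$. So $\F$ is a polarization functional.

The minimizer $u_0$ for $B$ is radial, smooth up to the boundary, and solves
$$
\Div\big(\nabla\Gamma(\nabla u_0)\big)=W'(u_0)\,.
$$
We have $u_0'(1)<0$, since otherwise the equation would give $u_0''(1)<0$, contradicting $u_0\geq0$. The linearized operator
$$
\mathcal L:=-\Div\big(D^2\Gamma(\nabla u_0)\nabla\,\cdot\,\big)+W''(u_0)
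$$
is invertible under Dirichlet conditions. We pull the equation on $K_\phi$ back to $B$ and apply the implicit function theorem in $C^{2,1/2}$. This gives solutions $u_\phi$ depending smoothly on small $\phi\in C^3$. By convexity they are the minimizers, so $\F$ has a second variation $Q$.

By Hadamard's formula, the derivative of $\phi\mapsto\F[K_\phi]$ in the direction $\chi$ is
$$
-\int_{\Sph^{N-1}}\Theta(|\nabla u_\phi|)\,\chi\,d\omega\,,\qquad\Theta(t):=tg'(t)-g(t)\,,
$$
where $\nabla u_\phi$ is evaluated at the boundary point in the direction $\omega$. Differentiating once more at the ball, we find for the bilinear form of $Q$
$$
2\,Q[\phi,\chi]=\Theta'(|u_0'(1)|)\int_{\Sph^{N-1}}\big(\partial_rv+u_0''(1)\,\phi\big)\chi\,d\omega\,.
$$
Here $\mathcal Lv=0$ in $B$ and $v=-u_0'(1)\phi$ on $\partial B$. The prefactor is positive, since $\Theta'(t)=tg''(t)$.

Choose a smooth odd $\phi\not\equiv0$ that vanishes on an open subset of the sphere, and suppose that $Q[\phi]=0$. Since $Q\geq0$, we then have $Q[\phi,\chi]=0$ for all $\chi$ of integral zero. So the odd function $\partial_rv+u_0''(1)\phi$ vanishes. Thus $v$ has zero Cauchy data on an open part of $\partial B$. By the unique continuation theorem for second order elliptic operators with smooth coefficients \cite{Ar}, $v\equiv0$, which contradicts $\phi\not\equiv0$. Hence condition (iii) of Theorem \ref{criterion} holds.
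\end{proof}

\end{document}
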